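\documentclass[12pt,a4paper]{article}
\title{A Lower Bound for the Number of Iterations of Every Deterministic Pivoting Rule on Abstract Cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\usepackage{amsmath,amssymb}
\newcommand{\qed}{\hfill$\blacksquare$\par}
\newcommand{\Play}{\mathrm{Play}}
\begin{document}
\maketitle
\begin{abstract}
We prove that every deterministic pivoting rule which chooses its pivots from the signs of the reduced costs
needs $2^{\Omega(n^{1/3})}$ iterations for some abstract objective function on the $n$-dimensional cube.
The rule may remember the whole run, compute without limit, and switch several coordinates at once.
Thus no such rule is polynomial, or even quasi-polynomial.
The best published bound for all these rules that we know is $\Omega(n^2/\log n)$, due to Schurr and Szab\'o \cite{ss}.
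Our instances are discounted decision problems in the monotone contraction model of Denardo.
In that model, they show that no such rule avoids a polynomial dependence on $1/(1-\theta)$,
where $\theta$ is the discount rate.
\end{abstract}

\section{Introduction}
A central question about the simplex method \cite{dantzig} is whether some pivoting rule makes it polynomial.
Since the example of Klee and Minty \cite{km}, candidates have mostly been ruled out one at a time.
Rules which remember their earlier pivots have been particularly hard to treat \cite{af,dfh,thomas}.
On the positive side, Kitahara and Mizuno \cite{kitahara}, extending an analysis of Ye \cite{ye},
bound the number of solutions generated by Dantzig's rule in terms of the ratio between
the largest and the smallest positive entries of basic feasible solutions.

The subexponential bounds which involve no such numerical parameter hold in an abstract setting.
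An \emph{abstract objective function} (AOF) on a polytope is a function on the vertices which has
exactly one local minimum in each face \cite{hoke,kalai97}.
On the $n$-cube, AOFs correspond to acyclic unique sink orientations \cite{sw}.
The randomized rule of Kalai \cite{kalai92} and of Matou\v{s}ek, Sharir and Welzl \cite{msw}
minimizes any AOF on the $n$-cube in an expected number of at most $e^{2\sqrt n}$ iterations \cite{g02};
see \cite{hz} for a recent improvement.
That rule only needs to know which edges at the current vertex are improving.

We consider all deterministic rules which use this information, with no restriction on memory or computation.
We show that each of them needs at least
\[
2^{\lfloor n^{1/3}/16\rfloor}-1
\]
iterations for some AOF on the $n$-cube.
The bound also holds for rules which switch many improving coordinates in one iteration, as policy iteration does.

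The closest earlier result is that of Schurr and Szab\'o \cite{ss}.
They prove a bound of $\Omega(n^2/\log n)$ for deterministic algorithms which may examine arbitrary vertices of the cube;
see \cite{ww,zwick} for recent discussions of that problem.
Exponential bounds on abstract cubes are known for particular deterministic rules \cite{ss05,thomas}.
Disser, Loho, Maat and Mosis \cite{dlmm} obtain superpolynomial bounds, on concrete instances,
for classes of ranking-based rules with restricted memory.
G\"artner \cite{g95} gives an exponential deterministic bound for abstract optimization problems,
a more general framework in which an oracle chooses the improving solution.

Like Schurr and Szab\'o, we use an adversary who fixes a few coordinates and starts again in a smaller face.
Their adversary fixes these coordinates forever, and so runs out of dimensions.
Ours releases them: it repeatedly replaces two sets of fixed coordinates by one new set with the same size bound.
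The order of the replacements is the familiar binary merging order, as in \cite{bs}.
The main difficulty is to prove that the answers still come from an AOF.
We do this by Lipschitz interpolation, using a random sign vector which is chosen only after the run has ended.

The interpolation produces a discounted decision problem in the model of Denardo \cite{denardo}.
For the discount rate $\theta$, the argument of \cite{ye,kitahara} gives an upper bound in this model
which is linear in $n$ and nearly linear in $1/(1-\theta)$.
We show that every deterministic rule of the above kind needs at least
\[
\frac12\min\left\{2^{n^{1/3}/16},\ \bigl(18n(1-\theta)\bigr)^{-1/3}\right\}-1
\]
iterations.
We do not claim that our instances are linear programs.
Our bounds do not cover randomized rules, or algorithms which examine vertices other than their iterates.

Section 2 defines the rules and the decision problems.
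Section 3 describes the adversary and proves the lower bound.
Section 4 treats the discount rate, and rules which read the reduced costs to a finite precision.

\section{The Simplex Method on Abstract Cubes}
Let $N=\{1,2,\dots,n\}$ and $Q=\{-1,1\}^n$.
To \emph{switch} a coordinate of a vertex $v\in Q$ is to change its sign.
We write $v^{(j)}$ for the neighbor of $v$ obtained by switching $j$.
A face of $Q$ is obtained by fixing some coordinates.
A function $f:Q\to\mathbb{R}$ is an AOF if neighbors have different values and every face contains exactly one vertex
with no better neighbor in that face.
The set of \emph{improving} coordinates at $v$ is
\[
D(v)=\{j\in N \mid f(v^{(j)})<f(v)\}.
\]
A vertex is optimal if and only if $D(v)=\emptyset$.
For example, a generic linear objective function on a combinatorial cube is an AOF,
and $D(v)$ then corresponds to the nonbasic variables with negative reduced costs.

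A \emph{pivoting rule} is any function which assigns a nonempty subset of $D(v^t)$ to each history
\[
\bigl(v^0,D(v^0),\ v^1,D(v^1),\ \dots,\ v^t,D(v^t)\bigr)
\]
with $D(v^t)\ne\emptyset$.
The next iterate $v^{t+1}$ is obtained by switching the coordinates in this subset.
The simplex method is the case in which the subset always has one element.

We construct AOFs from the following model \cite{denardo}.
For $z\in\mathbb{R}^n$, put $\rho(z)=\max\{0,z_1,\dots,z_n\}$.
A \emph{decision problem} with discount rate $\theta\in(0,1)$ consists of functions
$F_j^a:\mathbb{R}^n\to\mathbb{R}$, one for each state $j\in N$ and action $a\in\{-1,1\}$, such that
\begin{equation}
F_j^a(x)-F_j^a(x')\le\theta\rho(x-x')\qquad\text{for all }x,x'\in\mathbb{R}^n. \label{contraction}
\end{equation}
A Markov decision problem with two actions is the case $F_j^a(x)=c_j^a+\theta (p_j^a)^Tx$,
where each $p_j^a$ is a probability vector.
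By (\ref{contraction}), for each $v\in Q$ the map $F^v=(F_1^{v_1},\dots,F_n^{v_n})$ is monotone
and is a contraction in the maximum norm.
Let $x(v)$ be its fixed point, and define the objective value and the reduced costs by
\[
f(v)=\sum_{j\in N}x_j(v),\qquad \bar c_j(v)=F_j^{-v_j}(x(v))-x_j(v).
\]
The problem is \emph{nondegenerate} if $\bar c_j(v)\neq0$ for all $v$ and $j$.

The first lemma is the usual argument behind policy improvement.
\begin{lemma}\label{aof}
For a nondegenerate decision problem, $f$ is an AOF and $D(v)=\{j\mid\bar c_j(v)<0\}$.
If $v^*$ is optimal, then $x(v)\ge x(v^*)$ for all $v\in Q$.
\end{lemma}
{\bf Proof.}
Iterating the monotone contraction $F^w$ shows that $F^w(x)\le x$ implies $x(w)\le F^w(x)$,
and that $F^w(x)\ge x$ implies $x(w)\ge F^w(x)$.
The $j$-th entry of $F^w(x(v))-x(v)$ is $\bar c_j(v)$ if $w_j\ne v_j$, and is zero otherwise.
Taking $w=v^{(j)}$, we see that $f(v^{(j)})-f(v)$ has the sign of $\bar c_j(v)$.
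If $v$ is a local minimum of a face and $w\neq v$ lies in that face,
the same observation gives $x(w)\ge x(v)$ and $f(w)>f(v)$.
Hence the local minimum is unique, and the last assertion follows as well.\qed
\vspace{5mm}

Nondegeneracy can always be obtained by a small perturbation.
\begin{lemma}\label{perturb}
Every decision problem can be changed into a nondegenerate one with the same discount rate,
in such a way that all $x_j(v)$ and $\bar c_j(v)$ change by arbitrarily small amounts.
\end{lemma}
{\bf Proof.}
Add a constant $\xi_j$ to $F_j^1$ for each $j$.
This preserves (\ref{contraction}), and $x(v)$ and $\bar c(v)$ depend continuously on $\xi$.
The equation $\bar c_j(v)=0$ is equivalent to $x(v)=x(v^{(j)})$, so it suffices to exclude it when $v_j=-1$.
In that case $x(v)$ does not depend on $\xi_j$, and $\bar c_j(v)$ is $\xi_j$ plus a function of the other entries of $\xi$.
Thus the problem is nondegenerate for all $\xi$ outside a set of measure zero.\qed
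\vspace{5mm}

Table \ref{notations} lists the symbols used in the next section.
\begin{table}[ht]
\caption{Notations}
\label{notations}
\begin{center}
\begin{tabular}{|cll|}
\hline
$v^t$&:&the vertex at time $t$\\
$\tau^t$, $\tau^\alpha$&:&the target at time $t$, and in phase $\alpha$\\
$h$&:&the depth of the recursion\\
$k$, $d$&:&$2h$ and $\lceil6\sqrt{kn}\,\rceil$\\
$Y_\alpha$&:&the coordinates which are improving throughout phase $\alpha$\\
$H_\alpha$&:&the coordinates which are held fixed after phase $\alpha$\\
$K_\alpha$&:&the last $k$ coordinates switched in phase $\alpha$\\
$\kappa_\alpha$&:&the last coordinate switched in phase $\alpha$ (its key)\\
$r_t(j)$&:&the rank of coordinate $j$ at time $t$\\
\hline
\end{tabular}
\end{center}
\end{table}

\section{Analysis of an Arbitrary Pivoting Rule}
We fix a pivoting rule and an initial vertex $v^0$, and let the rule play against an adversary.
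At time $t$ the adversary chooses a \emph{target} $\tau^t\in Q$ and announces
\[
D^t=\{j\in N\mid v^t_j\ne\tau^t_j\}
\]
as the set of improving coordinates.
When the play is over, we construct a decision problem with $D(v^t)=D^t$ for all $t$.

The next lemma reduces this construction to a condition on pairs of times.
Its proof is a monotone version of McShane's extension formula \cite{mcshane}.
\begin{lemma}\label{interpolation}
Let $v^0,\dots,v^T\in Q$, $g^0,\dots,g^T\in[-1,1]^n$ and $\eta>0$. Suppose that
\begin{equation}
\max_{j\in N}\,(v^t_jg^t_j-v^s_jg^s_j)\ \ge\ \|g^t-g^s\|_\infty+\eta\qquad\text{for all }s<t. \label{pair}
\end{equation}
If $\theta\in(0,1)$ and $(1-\theta)(2T+2)\le\eta$, then there is a decision problem with discount rate $\theta$ such that
\begin{equation}
x_j(v^t)=-2t-v^t_jg^t_j,\qquad\bar c_j(v^t)=2v^t_jg^t_j\qquad\text{for all }t\text{ and }j. \label{values}
\end{equation}
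\end{lemma}
{\bf Proof.}
Put $y^t(j,a)=-2t-ag^t_j$ and $x^t_j=y^t(j,v^t_j)$, and define
\[
F_j^a(x)=\min_{0\le t\le T}\bigl\{y^t(j,a)+\theta\rho(x-x^t)\bigr\}.
\]
Since $\rho$ is subadditive, these functions satisfy (\ref{contraction}).
We claim that $F_j^a(x^s)=y^s(j,a)$, that is,
\[
y^s(j,a)-y^t(j,a)\le\theta\rho(x^s-x^t)\qquad\text{for all }t\ne s.
\]
If $t<s$, the left side is at most $-2(s-t)+2\le0$.
If $t>s$, then
\[
R:=\rho(x^s-x^t)=2(t-s)+\max_{i\in N}\,(v^t_ig^t_i-v^s_ig^s_i)\le2T+2,
\]
and (\ref{pair}) gives
\[
y^s(j,a)-y^t(j,a)\le2(t-s)+\|g^t-g^s\|_\infty\le R-\eta\le\theta R.
\]
This proves the claim. It follows that $x^s$ is the fixed point of $F^{v^s}$, and that
$\bar c_j(v^s)=y^s(j,-v^s_j)-y^s(j,v^s_j)=2v^s_jg^s_j$.\qed
\vspace{5mm}

For the rest of this section, let $h\ge1$ be an integer with $n\ge(16h)^3$, and put
\[
k=2h,\qquad d=\lceil6\sqrt{kn}\,\rceil,\qquad m_\ell=(6\ell-3)d\quad(1\le\ell\le h).
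\]
We have $d\le9\sqrt{hn}$ and $63^2<16^3$. Therefore
\begin{equation}
7hd\le n,\qquad 36kn\le d^2,\qquad 9k\le d. \label{parameters}
\end{equation}
The adversary uses the following standard sampling lemma.
\begin{lemma}\label{sample}
Let $X\subset N$, and let at most $2^h$ subsets of $X$ be given, each with at least $d$ elements.
Then some $S\subset X$ with $|S|\le4d/9$ contains at least $k$ elements of each of them.
\end{lemma}
{\bf Proof.}
Put each element of $X$ into $S$ independently with probability $8k/d$.
The expected number of elements of $S$ in a given subset is at least $8k$.
By Chernoff's bound, this number is less than $k$ with probability at most $e^{-k}$.
By Markov's inequality, $|S|>16kn/d$ with probability at most $1/2$.
Since $2^he^{-2h}<1/2$ and $16kn/d\le4d/9$, a suitable set exists.\qed
\vspace{5mm}

We now describe the adversary by a recursive procedure $\Play(\ell,I)$, where $0\le\ell\le h$ and $I\subset N$.
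A call continues the play from the current vertex, lets only coordinates in $I$ move, and returns a subset of $I$.
The play is divided into \emph{phases}, and the target is constant in each phase.
For a finished phase $\beta$, let $\tau^\beta$ be its target and let $Y_\beta$ be the set announced at its last time.
The announced sets decrease during a phase, so $Y_\beta\subset D^s$ for every time $s$ of $\beta$.

If $\ell=0$, the call does nothing and returns $\emptyset$. If $\ell\ge1$, it proceeds as follows.
\begin{enumerate}
\item Call $\Play(\ell-1,I)$, which returns a set $H'$.
Then call $\Play(\ell-1,I\setminus H')$, which returns a set $H''$.
Put $J=I\setminus(H'\cup H'')$.
\item Let $u$ be the current vertex. For each phase $\beta$ played in Step 1, put
\[
A_\beta=\{j\in J\cap Y_\beta\mid u_j=\tau^\beta_j\}.
\]
Call $\beta$ \emph{far} if $|A_\beta|\ge d$, and \emph{near} otherwise.
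Choose $S\subset J$ with $|S|\le4d/9$ such that $|S\cap A_\beta|\ge k$ for every far $\beta$.
\item Start a new phase $\alpha$ at $u$, with the target
\[
\tau^\alpha_j=\begin{cases}-u_j&\text{if }j\in J\setminus S,\\ u_j&\text{otherwise.}\end{cases}
\]
The phase ends with the iteration which brings the number of coordinates switched in it to at least $m_\ell+k$.
The vertex reached by that iteration does not belong to $\alpha$; it starts the next phase, if there is one.
List the switched coordinates in the order of switching, breaking ties by index.
Let $M$ consist of the first $m_\ell$ of them, let $K_\alpha$ consist of the last $k$,
and let $\kappa_\alpha$ be the last one. We call $\kappa_\alpha$ the \emph{key} of $\alpha$.
\item For each near $\beta$, put $B_\beta=(M\cap Y_\beta)\setminus A_\beta$.
Choose $S'\subset M$ with $|S'|\le4d/9$ such that $|S'\cap B_\beta|\ge k$ for every near $\beta$.
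Return $H_\alpha=S\cup S'\cup K_\alpha$.
\end{enumerate}
A coordinate is switched at most once in a phase, because afterwards it agrees with the target.
Note also that $H'$ and $H''$ are not returned. They are released, and $H_\alpha$ takes their place.

The next lemma shows that the procedure can be carried out, whatever the rule does.
\begin{lemma}\label{welldefined}
Suppose that $|I|\ge7\ell d$. Then all the choices in $\Play(\ell,I)$ can be made, and all the announced sets are nonempty.
The call plays $2^\ell-1$ phases and returns at most $d$ coordinates.
Each of its phases $\beta$ satisfies
\begin{equation}
|I\setminus Y_\beta|\le6\ell d. \label{width}
\end{equation}
\end{lemma}
{\bf Proof.}
We use induction on $\ell$, the case $\ell=0$ being trivial.
Since $|H'|\le d$, the induction hypothesis applies to both calls in Step 1.
They play $2^\ell-2$ phases, and each of these satisfies
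\[
|I\setminus Y_\beta|\le6(\ell-1)d+|H'|\le(6\ell-5)d.
\]
The set $S$ exists by Lemma \ref{sample}. By (\ref{parameters}),
\begin{equation}
|H'|+|H''|+|S|+m_\ell+k\le3d+m_\ell=6\ell d\le|I|. \label{room}
\end{equation}
Hence $|J\setminus S|\ge m_\ell+k$.
At each time of $\alpha$, fewer than $m_\ell+k$ coordinates have been switched in $\alpha$, so the announced set is nonempty.
For the same reason, (\ref{room}) gives (\ref{width}) for $\alpha$.
For a near phase $\beta$ we have
\[
|B_\beta|\ge|M|-|I\setminus Y_\beta|-|A_\beta|\ge(6\ell-3)d-(6\ell-5)d-d=d.
\]
Thus $S'$ exists by Lemma \ref{sample}, and $|H_\alpha|\le8d/9+k\le d$.\qed
\vspace{5mm}

The adversary executes $\Play(h,N)$, which is possible by (\ref{parameters}).
Let $0,1,\dots,T$ be the times at which it announces a set.
Each phase has at least one and at most $n$ times, so
\begin{equation}
2^h-1\le T+1\le n2^h. \label{length}
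\end{equation}

It remains to show that the announcements are consistent.
We regard the phases as the nodes of a complete binary tree.
If $\alpha$ is played in Step 3 of a call with $\ell\ge2$, its left and right children are the last phases of the two calls in Step 1.
Thus a phase is played immediately after all its proper descendants.
A time of $\alpha$ is \emph{late} if at least $m_\ell$ coordinates have already been switched in $\alpha$,
and \emph{early} otherwise. A phase may have no late time.

At the end of a phase $\alpha$, the current vertex agrees with $\tau^\alpha$ on $H_\alpha$.
These coordinates are excluded from $J$ in the parent of $\alpha$,
and from $I$ in the call for the right sibling of $\alpha$ if there is one. Hence
\begin{equation}
v^t_j=\tau^t_j=\tau^\alpha_j\qquad(j\in H_\alpha) \label{held}
\end{equation}
at every time $t$ at which $\alpha$ has ended and its parent has not.

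For a proper descendant $\beta$ of $\alpha$, we use the sets from Steps 2 and 4 for $\alpha$ to define
\[
W(\beta,\alpha)=\begin{cases}S\cap A_\beta&\text{if $\beta$ is far,}\\ S'\cap B_\beta&\text{if $\beta$ is near.}\end{cases}
\]
Every $j\in W(\beta,\alpha)$ satisfies
\begin{equation}
j\in H_\alpha\cap Y_\beta,\qquad\tau^\alpha_j=\tau^\beta_j,\qquad
v^t_j=\tau^\alpha_j\ \text{ at all late times $t$ of $\alpha$}. \label{witness}
\end{equation}
Indeed, if $\beta$ is far, then $\tau^\alpha_j=u_j=\tau^\beta_j$, and $j$ does not move in $\alpha$.
If $\beta$ is near, then $\tau^\alpha_j=-u_j=\tau^\beta_j$, and $j\in M$ is switched before the late times.
We also put $W(\alpha,\alpha)=K_\alpha$.
There are fewer than $4^h$ sets $W(\beta,\alpha)$ in all, and each has at least $k$ elements.

Next we assign ranks to the coordinates.
For a phase $\alpha$, follow the path from the root to $\alpha$.
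Each time the path moves to a right child, record the left sibling of that child.
Let $P(\alpha)$ be the resulting list. For a time $t$ of $\alpha$, define
\[
L(t)=\begin{cases}
P(\alpha)\text{ followed by }\alpha&\text{if $t$ is late,}\\
P(\alpha)\text{ followed by the children of }\alpha&\text{if $t$ is early,}
\end{cases}
\]
where the children, if any, are listed from left to right.
This list has at most $h$ entries.
The \emph{rank} $r_t(j)$ is the first position in $L(t)$ of a phase with key $j$,
and it is $h+1$ if there is no such phase.
If $\lambda$ occurs in $L(t)$, then either $t$ is a time of $\lambda$, or (\ref{held}) applies to $\lambda$. Therefore
\begin{equation}
\tau^t_{\kappa_\lambda}=\tau^\lambda_{\kappa_\lambda}\qquad\text{for every phase $\lambda$ in }L(t). \label{keys}
\end{equation}

For $s<t$, we say that a coordinate $j$ \emph{separates} $s$ and $t$ if
\[
v^s_j\ne\tau^s_j=\tau^t_j=v^t_j.
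\]
The following lemma is the purpose of the construction.
Two times with different targets are separated either by many coordinates,
or by one coordinate which precedes, in rank, all the coordinates where the targets differ.
\begin{lemma}\label{separation}
For all $0\le s<t\le T$, at least one of the following holds.
\begin{enumerate}
\item[{\rm(a)}] $\tau^s=\tau^t$, and some coordinate separates $s$ and $t$.
\item[{\rm(b)}] For one of the sets $W(\beta,\lambda)$, every $j\in W(\beta,\lambda)$ separates $s$ and $t$
and satisfies $\tau^t_j=\tau^\lambda_j$.
\item[{\rm(c)}] There are an integer $p\ge1$ and a coordinate $j$ separating $s$ and $t$ such that
$r_s(j),r_t(j)\le p$, while $r_s(i),r_t(i)>p$ for every $i$ with $\tau^s_i\ne\tau^t_i$.
\end{enumerate}
\end{lemma}
{\bf Proof.}
Let $\alpha$ be the phase of $s$.
If $t$ is also a time of $\alpha$, then any coordinate switched between $s$ and $t$ gives (a).

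Otherwise, among $\alpha$ and its ancestors, let $\lambda$ be the highest phase which has ended at time $t$.
It is not the root, and its parent has not ended, so (\ref{held}) applies to $\lambda$.
If $\lambda\ne\alpha$, then (\ref{held}) and (\ref{witness}) give (b) for the set $W(\alpha,\lambda)$.

Now let $\lambda=\alpha$, and let $\pi$ be the parent of $\alpha$.
If $s$ is early, no coordinate of $K_\alpha$ has been switched in $\alpha$ before time $s$.
Then (\ref{held}) gives (b) for $W(\alpha,\alpha)$.
If $t$ is a late time of $\pi$, then (\ref{witness}) gives (b) for $W(\alpha,\pi)$.

In the remaining case $s$ is late, so $L(s)=(P(\alpha),\alpha)$.
Moreover, either $t$ is an early time of $\pi$, or $\alpha$ is a left child and
the phase of $t$ lies in the subtree of its right sibling.
If $\alpha$ is a left child, then $P(\alpha)=P(\pi)$, and in both situations $L(t)$ begins with $(P(\pi),\alpha)$.
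If $\alpha$ is a right child, then $L(t)=L(s)$.
Thus $L(s)$ is always an initial part of $L(t)$. Let $p$ be its length.

The key $j=\kappa_\alpha$ is switched in the last iteration of $\alpha$, so $v^s_j\ne\tau^\alpha_j$.
By (\ref{held}) it separates $s$ and $t$, and its rank is at most $p$ at both times.
If a coordinate $i$ has rank at most $p$ at either time, it is the key of a phase which occurs in both lists.
Then $\tau^s_i=\tau^t_i$ by (\ref{keys}). This proves (c).\qed
\vspace{5mm}

We now choose magnitudes for the reduced costs so that (\ref{pair}) holds in all three cases.
\begin{lemma}\label{magnitudes}
Let $0<\varepsilon\le1$ and $\eta=\varepsilon3^{-h-2}$.
There are numbers $e_t(j)\in[0,\varepsilon/3]$ such that the vectors given by
$g^t_j=\tau^t_j(1-e_t(j))$ satisfy {\rm(\ref{pair})}.
\end{lemma}
{\bf Proof.}
Choose $\sigma\in Q$ uniformly at random.
For each set $W(\beta,\lambda)$, the probability that $\sigma_j\ne\tau^\lambda_j$ for all its elements $j$
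is at most $2^{-k}=4^{-h}$.
There are fewer than $4^h$ sets, so we can fix $\sigma$ such that every $W(\beta,\lambda)$
contains a coordinate $j$ with $\sigma_j=\tau^\lambda_j$. Define
\[
e_t(j)=\begin{cases}0&\text{if }\tau^t_j=\sigma_j,\\ 3^{r_t(j)}\eta&\text{if }\tau^t_j\ne\sigma_j.\end{cases}
\]
Since $r_t(j)\le h+1$, we have $e_t(j)\le\varepsilon/3\le1/3$.

Let $s<t$. If $j$ separates $s$ and $t$, then
\begin{equation}
v^t_jg^t_j-v^s_jg^s_j=2-e_s(j)-e_t(j)\ge\frac43. \label{gain}
\end{equation}
We must find such a $j$ for which this value is at least $|g^t_i-g^s_i|+\eta$ for every $i$.
If $\tau^s_i=\tau^t_i$, then $|g^t_i-g^s_i|\le1/3$, and any separating $j$ suffices.
This settles case (a) of Lemma \ref{separation}.
If $\tau^s_i\ne\tau^t_i$, then exactly one of these two signs differs from $\sigma_i$, and hence
\begin{equation}
|g^t_i-g^s_i|=2-e_s(i)-e_t(i)\le2-3^{\min\{r_s(i),r_t(i)\}}\eta. \label{change}
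\end{equation}
In case (b), the choice of $\sigma$ provides a separating $j$ with $\tau^s_j=\tau^t_j=\sigma_j$.
The value in (\ref{gain}) is then $2$, while the value in (\ref{change}) is at most $2-3\eta$.
In case (c), the value in (\ref{gain}) is at least $2-2\cdot3^p\eta$,
while the value in (\ref{change}) is at most $2-3^{p+1}\eta$.
In both cases the difference is at least $\eta$.\qed
\vspace{5mm}

Combining the lemmas gives the main result.
\begin{theorem}\label{main}
Let $h\ge1$ and $n\ge(16h)^3$ be integers, and let $\theta\in(0,1)$ satisfy $1/(1-\theta)\ge18n6^h$.
For every pivoting rule and every initial vertex, there is a nondegenerate decision problem with $n$ states
and discount rate $\theta$ on which the rule performs at least $2^h-1$ iterations.
\end{theorem}
{\bf Proof.}
Let the rule play against $\Play(h,N)$, and take the vectors $g^t$ of Lemma \ref{magnitudes} with $\varepsilon=1$.
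By (\ref{length}),
\begin{equation}
\frac{2T+2}{\eta}\le\frac{2n2^h\,3^{h+2}}{\varepsilon}=\frac{18n6^h}{\varepsilon}. \label{discount}
\end{equation}
Thus Lemma \ref{interpolation} gives a decision problem with discount rate $\theta$ and
\[
\bar c_j(v^t)=2v^t_j\tau^t_j(1-e_t(j)).
\]
This number is negative for $j\in D^t$ and positive otherwise.
By Lemma \ref{perturb} we may make the problem nondegenerate without changing these signs.
Lemma \ref{aof} then gives $D(v^t)=D^t$ for $0\le t\le T$.

The rule is deterministic, so by induction on $t$ it generates $v^0,\dots,v^T$ on this problem.
None of these vertices is optimal, by Lemma \ref{welldefined}.
Hence the rule performs at least $T+1\ge2^h-1$ iterations.\qed
\vspace{5mm}

Taking $h=\lfloor n^{1/3}/16\rfloor$ and using Lemma \ref{aof}, we obtain the bound stated in the introduction.
\begin{corollary}\label{cube}
For every pivoting rule and every initial vertex, there is an AOF on the $n$-cube on which the rule performs at least
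$2^{\lfloor n^{1/3}/16\rfloor}-1$ iterations.
\end{corollary}

\section{Applications to Discounted Decision Problems}
\subsection{Dependence on the Discount Rate}
Howard's rule switches all the improving coordinates, so it is a pivoting rule in our sense.
The argument of Ye \cite{ye} and of Kitahara and Mizuno \cite{kitahara} eliminates one action
after each block of iterations.
In the form developed for Howard's rule in \cite{hmz,scherrer}, it needs only (\ref{contraction}).
We include the short proof for comparison with our lower bound.
\begin{lemma}\label{upper}
On a nondegenerate decision problem, Howard's rule performs at most $nq$ iterations, where
$q=\lfloor\frac1{1-\theta}\ln\frac1{1-\theta}\rfloor+1$.
\end{lemma}
{\bf Proof.}
Let $v^*$ be optimal, and put $x^*=x(v^*)$, $E_t=\|x(v^t)-x^*\|_\infty$ and $s_j^a=F_j^a(x^*)-x^*_j$.
Exactly $n$ of the numbers $s_j^a$ are positive.
By Lemma \ref{aof} and its proof,
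\[
x^*\le x(v^{t+1})\le F^{v^{t+1}}(x(v^t))\le F^{v^*}(x(v^t)),
\]
so $E_{t+1}\le\theta E_t$.
For $a=v^t_j$, condition (\ref{contraction}) gives
\[
s_j^a\le x_j(v^t)-x^*_j\le s_j^a+\theta E_t.
\]
If $v^t$ is not optimal, the second inequality shows that it uses an action with $s_j^a\ge(1-\theta)E_t>0$.
Since $\theta^q<1-\theta$, the first inequality shows that this action is never used from time $t+q$ on.
This can happen for at most $n$ actions, so the run ends by time $nq$.\qed
\vspace{5mm}

One might hope for a rule whose bound is polynomial in $n$ and $\log\frac1{1-\theta}$.
The next result shows that there is none among our rules.
\begin{corollary}
For every $n$, every $\theta\in(0,1)$ and every pivoting rule, there is a nondegenerate decision problem with $n$ states
and discount rate $\theta$ on which the number of iterations is at least
\[
\frac12\min\left\{2^{n^{1/3}/16},\ \bigl(18n(1-\theta)\bigr)^{-1/3}\right\}-1.
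\]
\end{corollary}
{\bf Proof.}
Let $\mu$ be the minimum in the statement. There is nothing to prove if $\mu<2$.
Otherwise put $h=\lfloor\log_2\mu\rfloor\ge1$.
Then $n\ge(16h)^3$ and $6^h\le\mu^3\le1/(18n(1-\theta))$.
Theorem \ref{main} gives at least $2^h-1\ge\mu/2-1$ iterations.\qed

\subsection{Rules with Numerical Information}
In the problems we have constructed, all the reduced costs along the run have nearly the same absolute value.
Reading them to a precision chosen in advance therefore does not help.
For an integer $b\ge0$, a \emph{rule with precision $b$} is a deterministic rule which receives at each iterate $v$,
in addition to $D(v)$, all the numbers $x_j(v)$ and $\bar c_j(v)$ rounded to the nearest multiple of $2^{-b}$.
An example is Dantzig's rule applied to the rounded reduced costs, with any deterministic way of breaking ties.
\begin{corollary}
Let $h\ge1$, $n\ge(16h)^3$ and $1/(1-\theta)\ge36n2^b6^h$.
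Every rule with precision $b$ performs at least $2^h-1$ iterations on some nondegenerate decision problem
with $n$ states and discount rate $\theta$.
\end{corollary}
{\bf Proof.}
Let the adversary execute $\Play(h,N)$ and report, at time $t$, the integers
\[
\hat x^t_j=-2t-v^t_j\tau^t_j,\qquad\hat c^t_j=2v^t_j\tau^t_j.
\]
They are determined by $t$ and $D^t$.
Repeat the proof of Theorem \ref{main} with $\varepsilon=2^{-b-1}$, which is allowed by (\ref{discount}).
By (\ref{values}) and Lemma \ref{magnitudes}, the numbers $x_j(v^t)$ and $\bar c_j(v^t)$ differ from the reported integers
by at most $2\varepsilon/3$.
After a sufficiently small perturbation in Lemma \ref{perturb}, they still differ by less than $\varepsilon$.
Hence they are rounded to exactly the reported integers, and the rule repeats its play.\qed

\end{document}
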